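\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\def\W{{\cal W}}
\def\M{{\cal M}}
\def\T{{\cal T}}
\def\Cy{{\cal C}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\H{{\mathbb H}}
\def\eps{\varepsilon}
\def\Re{{\mathrm{Re}\,}}
\def\Im{{\mathrm{Im}\,}}

\begin{document}

\title{Tori in the three-space and the Willmore problem\\ in long conformal classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{sec1}

The Weierstrass representation attaches a Dirac operator to a surface in
$\R^3$ or $\R^4$. The Willmore functional $\W=\int H^2d\mu$ then becomes, up to a
constant, the squared $L^2$ norm of the potential \cite{T1,PP,T}. The soliton
deformations of tori studied in \cite{T1,T} preserve both $\W$ and the
conformal class. One purpose of this theory has been to find, by means of the
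Dirac operator, the tori of least energy in each conformal class; see
\cite{T1} and the program of Schmidt \cite{Sch}.

The absolute minimum of $\W$ on tori is $2\pi^2$. This was proved for $\R^3$ in
\cite{MN} and, for every codimension, in the recent preprint \cite{Wn}. Much less
is known in a prescribed conformal class. Put
$$
\Sigma_{\alpha,T}=\C/\bigl(2\pi\Z+(\alpha+iT)\Z\bigr),\qquad |\alpha|\le\pi,
$$
and let $\M(\alpha,T)$ be the infimum of $\W$ over the smooth conformal
immersions of $\Sigma_{\alpha,T}$ into $\R^3$. Kuwert and Sch\"atzle \cite{KS}
proved that it is attained if $\M<8\pi$. Minimizers were identified near the
square class by Ndiaye and Sch\"atzle \cite{NS} and by Heller and Ndiaye \cite{HN}.

For rectangular classes with $T>2\sqrt3\,\pi$ the minimizers are conjectured to
be the two-lobed Delaunay tori, which are rotational tori of constant mean
curvature in $S^3$ (see \cite{KSS,HP}). Heller, Heller and Ndiaye
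\cite{HHN,HHN2} studied their stability and characterized them among isothermic
tori. To our knowledge, their minimality has not been proved for any $T$. Nor has
it been known whether $\M<8\pi$ holds in every conformal class.

We answer both questions for long tori. For all sufficiently large $T$ we prove
the following:

\begin{itemize}
\item
in the rectangular class $\Sigma_{0,T}$ the Delaunay conjecture is true: the
minimum of $\W$ is attained, and every minimizer is M\"obius equivalent to a
two-lobed Delaunay torus (Theorem \ref{delaunay});

\item
if $|\alpha|\ge e^{-T/7}$, then $\M(\alpha,T)>8\pi$ (Theorem \ref{twist}). Thus
long tori of energy below $8\pi$ exist only exponentially close to the
rectangular classes.
\end{itemize}

Our bound on $T$ is not effective, and the conjecture remains open for
the intermediate values of $T$.

The proofs use the Dirac operator with a complex potential, as in the
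four-dimensional theory \cite{T}. Its potential is the M\"obius invariant Hopf
field $\kappa$, and its kernel is two-dimensional over the quaternions. For a long torus of
energy about $8\pi$, the potential is close to a sum of two solitons. We average
$\kappa$ over the short circles and correct the average so that it is again the
potential of a closed torus. The correction costs less energy than the averaging
gains, except along three directions at each soliton. These directions are
controlled by the fact that the surface lies in a three-sphere.

That degenerating tori have energy at least $8\pi$ in the limit is due to
Kuwert and Li \cite{KL} and Rivi\`ere \cite{R}. The limiting picture of two
spheres joined by catenoids was established by Scharrer and West \cite{SW}. In \S\ref{sec3} we prove the
form of it that we need.

\section{Explicit formulas for the Dirac operator and for tori of revolution}
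\label{sec2}

We identify $\R^3$ with $\Im\H$ and $\C$ with $\R+\R i\subset\H$. For $\H$-valued
functions we write
$$
\langle\phi,\psi\rangle=\int\bar\phi\psi\,dx\,dy,\qquad
(\phi,\psi)=\Re\langle\phi,\psi\rangle,\qquad \|\psi\|=\|\psi\|_2 .
$$

Let $f$ be a conformal immersion of $\Sigma=\Sigma_{\alpha,T}$, with parameter
$z=x+iy$ and unit normal $N$ directed along $f_x\times f_y$. Put
$$
e^u=|f_x|,\qquad h=He^u,\qquad \kappa=2e^{-u}f_{zz}\cdot N .
$$
The Gauss equation reads
\begin{equation}
\label{gauss}
\Delta u=|\kappa|^2-h^2,\qquad\mbox{so that}\qquad \W(f)=\|h\|^2=\|\kappa\|^2 .
\end{equation}
There is a function $\chi:\C\to\H\setminus\{0\}$, unique up to a sign, such that
$$
f_x=\bar\chi j\chi,\qquad f_y=\bar\chi k\chi .
$$
The periods multiply $\chi$ by signs. An $\H$-valued function with the same
signs will be called a spinor. Put
$$
D=-k\,\partial_x-j\,\partial_y .
$$
This operator is self-adjoint and commutes with right multiplication by $\H$.

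\begin{proposition}[cf. \cite{PP,BLPP}]
\label{dirac}
We have $\chi_x-i\chi_y=hk\chi$. The spinors $\psi=\bar\chi^{-1}$ and $\psi f$
lie in the kernel of $D-\kappa$. The potential $\kappa$ is invariant under
orientation-preserving M\"obius transformations and changes sign under $f\to-f$.
\end{proposition}

{\sc Proof.} Let $h_{11},h_{12},h_{22}$ be the coefficients of the second
fundamental form, multiplied by $e^{-u}$. Then $2h=h_{11}+h_{22}$ and
$2\kappa=h_{11}-h_{22}-2ih_{12}$. The Gauss--Weingarten equations are
$$
2\chi_x\chi^{-1}=u_x+u_yi-h_{12}j+h_{11}k,\qquad
2\chi_y\chi^{-1}=u_y-u_xi-h_{22}j+h_{12}k .
$$
The same formulas, with the signs of the real parts reversed, hold for
$\psi=e^{-u}\chi$. This gives the equation for $\chi$ and
$D\psi=-k(\psi_x+i\psi_y)=\kappa\psi$. The equation for $\psi f$ follows from
$\psi f_x+i\psi f_y=(j+ik)\chi=0$. A direct similarity multiplies $\psi$ by a constant on
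the right. The inversion $f\to(f-c)^{-1}$ replaces $\psi$ by $-\psi(f-c)$. Neither
changes $\kappa$. This proves the proposition.

\medskip

For $\psi=\psi_1-k\psi_2$ with complex $\psi_1,\psi_2$, the equation
$D\psi=\kappa\psi$ is the Dirac equation of \cite{T} with $U=\kappa/2$.

We call $\psi$ {\sl symmetric} if $\psi=\varphi(y)e^{ix/2}$, where $\varphi$ takes
values in the field $\R+\R j$. For a real potential $q(y)$ and a symmetric $\psi$,
the equation $D\psi=q\psi$ is the Zakharov--Shabat system
\begin{equation}
\label{zs}
\varphi'=-\tfrac12\bar\varphi+jq\varphi .
\end{equation}
Its transfer matrices lie in $SL(2,\R)$. The angle $\beta$ of
$\varphi=|\varphi|e^{j\beta}$ satisfies
\begin{equation}
\label{pruefer}
\beta'=q+\tfrac12\sin2\beta .
\end{equation}

Suppose that $q$ is smooth and $T$-periodic and that the monodromy of (\ref{zs}) is $-1$.
Take two solutions $\varphi,\tilde\varphi$ with unit Wronskian and put
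$p=\tilde\varphi/\varphi$. Then $p'=j\varphi^{-2}$, and the $j$-component of $p$ is
$|\varphi|^{-2}$. So $p$ is a closed unit speed curve in the hyperbolic
half-plane, with curvature $-2q$. Rotating it about the boundary line gives a
conformal immersion of $\Sigma_{0,T}$ with
$\W=2\pi\int_0^Tq^2dy=\|q\|^2$ (cf. \cite{LaS}).

The next lemma replaces this closing condition by an inequality. The idea is the
halving argument known from the isoperimetric problem.

\begin{lemma}
\label{halving}
Let $q$ be smooth, real and $T$-periodic, and let $\Phi:\beta(0)\mapsto\beta(T)$
be the period map of (\ref{pruefer}). If $\Phi(\beta)\ge\beta+\pi$ for all
$\beta$, then $\M(0,T)\le\|q\|^2$.
\end{lemma}

{\sc Proof.} Let $\Phi_y$ be the map given by (\ref{pruefer}) on $[y,y+T/2]$. It is
increasing and commutes with translation by $\pi$. Its rotation number
$R(y)=\lim\Phi_y^l(0)/l$ is continuous in $y$. The composition $\Phi_{y+T/2}\Phi_y$ is conjugate
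to $\Phi$, so $\Phi_{y+T/2}\ge\Phi_y^{-1}+\pi$. Hence $R(y)+R(y+T/2)\ge\pi$.

Choose $y$ with $R(y)=R(y+T/2)$. Both numbers are then at least $\pi/2$. Take the
half period on which $\int q^2$ is smaller, and multiply $q$ there by a factor in
$(0,1]$ so that the rotation number becomes $\pi/2$. Extend the result with period
$T/2$. The new potential has norm at most $\|q\|$. Its transfer matrix $g$ over a
half period has trace zero, so $g^2=-1$.

The gradient of $\mathrm{tr}\,g$ with respect to the potential is
$\mathrm{tr}(Jg(y))$, where $J$ is the rotation by $\pi/2$ and $g(y)$ is conjugate to $g$.
It does not vanish, because $g$ is elliptic. So the new potential is an $L^2$ limit of smooth
$T/2$-periodic potentials with $\mathrm{tr}\,g=0$. Each of them gives a torus of
revolution. This proves the lemma.

\medskip

The basic example is the catenoid, for which $\kappa$ is the soliton
$\rho=1/\cosh y$. Here
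$$
\psi_0=\varphi_0e^{ix/2},\qquad
\varphi_0=\frac{e^{y/2}-je^{-y/2}}{\sqrt2\cosh y},\qquad
\chi_0=\psi_0\cosh y,
$$
$$
f_0=\cosh y\cdot ke^{ix}+yi,\qquad N_0=i\tanh y-\rho\,ke^{ix}.
$$
We have $D\psi_0=\rho\psi_0$ and $|\psi_0|^2=\rho$. On the cylinder
$\Cy=\C/2\pi\Z$ we have $\|\rho\|^2=4\pi$.

\section{Long tori of small energy}
\label{sec3}

From now on we consider a sequence of conformal immersions
$f:\Sigma_{\alpha,T}\to\R^3$ such that
\begin{equation}
\label{seq}
T\to\infty,\qquad \W(f)\le8\pi+o(1).
\end{equation}
We omit the index of the sequence and pass to subsequences without mention. A
limit ``near $y_*$'' is a limit on $\Cy$ taken after shifting the level $y=y_*$
to $y=0$.

Let $[\,\cdot\,]$ denote the average over $x$. By (\ref{gauss}),
$[u]''=[|\kappa|^2]-[h^2]$, so $[u]'$ is uniformly bounded. Moreover,
\begin{equation}
\label{green}
u-[u]=\Gamma*(|\kappa|^2-h^2),\qquad
\Gamma=\frac1{2\pi}\log\bigl|1-e^{ix-|y|}\bigr|,
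\end{equation}
where the convolution is taken on $\Cy$. The kernel $\Gamma$ is bounded above,
has a logarithmic singularity and decays exponentially.

\begin{lemma}
\label{local}
Suppose that $h\to0$ in $L^2_{loc}$ near $y_*$. Normalize $f$ by $[u](0)=0$ and
$f(0)=0$. Then $f$ and $[u]$ converge locally uniformly, $\chi\to\chi_\infty$
in every $L^p_{loc}$, $p<\infty$, and $u\to u_\infty=\log|\chi_\infty|^2$ in $L^1_{loc}$.
Moreover,
$$
\chi_\infty=\sum_l e^{l(y+ix)}c_l,\qquad
|\chi_\infty|^2\le Ce^{[u_\infty]},\qquad [\bar\chi_\infty j\chi_\infty]=0 ,
$$
where $c_l\in\H$ and $l$ runs over $\Z$ or $\Z+\frac12$.
\end{lemma}

{\sc Proof.} By (\ref{green}), $u$ is bounded in $W^{1,3/2}_{loc}$ and
$u-[u]\le C+|\Gamma|*h^2$. The local mass of $h^2$ tends to zero. Hence Jensen's
inequality bounds $e^u=|\chi|^2$ in every $L^p_{loc}$, as in \cite{BM}. The equation
$\chi_x-i\chi_y=hk\chi$ then bounds $\chi$ in $W^{1,3/2}_{loc}$. This gives the convergence
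statements. The limit satisfies $\chi_x=i\chi_y$, which gives the expansion. The
last two relations are the limits of the bound for $u-[u]$ and of $[f_x]=0$. This
proves the lemma.

\begin{proposition}
\label{two}
After applying M\"obius transformations to the sequence (\ref{seq}), there are
levels $y_1,y_2$ and signs $\sigma_1,\sigma_2$ with the following properties.

1) The distance $\ell$ between $y_1$ and $y_2$ in $\R/T\Z$ is at least $cT$, where $c>0$
does not depend on the index. The spinors are antiperiodic in $x$, and
$$
\|\kappa-q_*\|\to0,\qquad q_*=\rho_1+\rho_2,\qquad
\rho_a=\sigma_a\sum_{l\in\Z}\rho(y-y_a+lT).
$$

2) Near $y_a$, after a direct similarity, $\sigma_af\to f_0$ locally uniformly.
The corresponding spinors $\chi,\psi$ tend to $\chi_0,\psi_0$ in every $L^p_{loc}$, $p<\infty$.

3) If the immersions are embeddings, then $\sigma_1=\sigma_2$.
\end{proposition}

{\sc Proof.} {\sl Step 1: the slopes are nonzero integers.} Push the measures
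$[|\kappa|^2]dy$ and $[h^2]dy$ forward to $\R/\Z$ by $t=y/T$. Let $\mu^+$ and $\mu^-$ be
their limits. Both have mass at most $4$, and $\mu^+$ is not affected by M\"obius
transformations. Off the atoms of these measures, $[u]'(Tt)$ converges to a function $m(t)$ of mean
zero with $m'=\mu^+-\mu^-$.

If $t$ is not an atom, apply Lemma \ref{local} near $Tt$. By (\ref{green}),
$u_\infty=m(t)y$. Hence $\chi_\infty$ consists of the single term with $2l=m(t)$. The
condition $[\bar\chi_\infty j\chi_\infty]=0$ excludes $l=0$. So $m$ is a step
function with values in $\Z\setminus\{0\}$. The limit of $f$ near $Tt$ is an
$|m(t)|$-fold cover of a punctured plane.

{\sl Step 2: there are two necks.} Let $t$ be a point which is not an atom of
$\mu^-$ and does not lie in the rational span of $1$ and the atoms of $\mu^+$.
This excludes only countably many points. In the normalization near $Tt$, apply inversions whose
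centers lie off the surfaces and tend to a point on the normal line through the
puncture, off the plane.

The new conformal factor tends to $m(t)y-\log(e^{2m(t)y}+d)$ up to a constant, where $d>0$.
Its slope decreases from $|m(t)|$ to $-|m(t)|$. So the step function $\tilde m$ of the
inverted sequence has a downward jump of size at least $2|m(t)|$ at $t$.

This is not its only downward jump. Indeed, upward jumps occur only at atoms of
$\mu^+$. For an integer-valued step function of mean zero, the sum of the jumps
multiplied by their positions is an integer. So a single downward jump at $t$
would contradict the choice of $t$.

The downward jumps add up to at most $4$, so $|m(t)|=1$. In particular the spinors
are antiperiodic in $x$. The same argument applies to the inverted sequence and gives
$|\tilde m|=1$. Hence $\tilde m$ has exactly two downward and two upward jumps, each of
size $2$, and they exhaust both measures. We replace $f$ by the inverted
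sequence. Then $\mu^+=2\delta_{t_1}+2\delta_{t_2}$ with $t_1\ne t_2$, and $\mu^-$
vanishes near $t_1$ and $t_2$.

{\sl Step 3: the necks are catenoids.} Fix a small $\delta>0$, and let $y_a$ be a
minimum point of $[u]$ on $|y/T-t_a|\le\delta$. Then $y_a/T\to t_a$. On this
interval $\int[h^2]dy\to0$, and therefore $|[u]'|\le1+o(1)$. Lemma \ref{local} applies
near $y_a$ and gives $|\chi_\infty|^2\le Ce^{|y|}$. Thus
$$
\chi_\infty=e^{(y+ix)/2}c_++e^{-(y+ix)/2}c_- .
$$
Both coefficients are nonzero, since $[u_\infty]$ has a minimum at $0$.

The condition $[\bar\chi_\infty j\chi_\infty]=0$ says that $\bar c_+jc_-$ is real. So
$c_-=-\sigma_ajc_+$ with $\sigma_a\in\R$, and
$|\chi_\infty|^2=|c_+|^2(e^y+\sigma_a^2e^{-y})$. The position of the minimum gives
$\sigma_a=\pm1$. After a rotation and a translation, $\sigma_af$ therefore tends to $f_0$.

By (\ref{gauss}), $|\kappa|^2dx\,dy\to\rho^2dx\,dy$ near $y_a$. This limit has no atoms,
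so (\ref{green}) and Jensen's inequality bound $e^{-u}$ in every $L^p_{loc}$. This
proves 2). The equation $D\psi=\kappa\psi$ now shows that
$\kappa\rightharpoonup\sigma_a\rho$ near $y_a$. These two weak limits account for the
whole of $\|\kappa\|^2\le8\pi+o(1)$, which proves 1).

{\sl Step 4: the signs.} Normalize $f$ near $y_a$. We claim that $f(z)\to\infty$
whenever the distance from $y$ to $y_a$ tends to infinity. Suppose instead that $f(z)\to p$ for such a sequence of points. Invert at
a point $c\ne p$ lying off all the surfaces and off the limit catenoid.

The inverted catenoid has energy $8\pi$. Hence, for suitable large $R$, the inverted part $S$ with
$\mathrm{dist}(y,y_a)\ge R$ has small energy, and its boundary is short and close to the
origin. But $S$ contains a point $p'$ at a fixed distance from the origin. This
contradicts Simon's monotonicity inequality \cite{Sim} in its version with boundary \cite{R},
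$$
4\pi\le\W(S)+2\,\frac{\mathrm{length}(\partial S)}{\mathrm{dist}(p',\partial S)} .
$$

Now let $f$ be an embedding. Let $\Omega_a$ be the component of
$S^3\setminus f(\Sigma)$ containing the center of the $a$-th catenoid. Take the disc of radius
$2$ in the plane of the waist, moved slightly so as to be transversal to the surface. By the
claim, it meets the surface in a cycle lying in the neck. This cycle winds once
about the axis and bounds in $\overline\Omega_a$. So the circle $y=\mathrm{const}$ bounds in
$\overline\Omega_a$.

By the Mayer--Vietoris sequence, a nonzero class in
$H_1(\Sigma)$ cannot bound on both sides. Hence $\Omega_1=\Omega_2$. The normal of the
limit catenoid points towards its axis exactly when $\sigma_a=1$. The intersection
number with a radial segment is stable under uniform convergence, so $N$ points
into $\Omega_a$ exactly when $\sigma_a=1$. Thus $\sigma_1=\sigma_2$. This proves the
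proposition.

\section{The Dirac operator near two solitons}
\label{sec4}

{\sc One soliton.}
The map $N_0$ identifies $\Cy$ with the twice punctured unit sphere, whose area
element is $\rho^2dx\,dy$. For a complex function $\nu\in L^2(\Cy)$ write
$$
\nu=\rho(v+iw),\qquad V=v+wN_0 ,
$$
with real $v$ and $w$. Then $\|\nu\|^2=\int_{S^2}|V|^2$. For an $\H$-valued function
$\lambda$, direct computation gives
\begin{equation}
\label{sphere}
\bar\psi_0(D-\rho)(\psi_0\lambda)=\rho^2\T\lambda,\qquad
\bar\psi_0\nu\psi_0=\rho^2V,
\end{equation}
where $\T\lambda=\rho^{-2}(N_{0x}\lambda_y-N_{0y}\lambda_x)$.

We have $\T=iL_1+jL_2+kL_3$, where $L_1,L_2,L_3$ are the rotation fields
$N_0\times\nabla$ on $S^2$. So $\T$ is self-adjoint, and
$$
\T^2+\T=-\Delta_{S^2},\qquad \T(N_0\lambda)=-N_0(\T+2)\lambda .
$$
The kernel of $\T$ consists of the constants. On spherical harmonics of degree
$l\ge1$ its eigenvalues are $l$ and $-l-1$. The eigenspace for $-2$ is $N_0\H$.
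We define $\T^{-1}$ to be zero on constants, and put
$$
\lambda_\nu=\T^{-1}V,\qquad
B(\nu)=(\psi_0,\nu\psi_0\lambda_\nu)=\Re\int_{S^2}V\lambda_\nu .
$$
Let $\Pi$ be the real orthogonal projection onto the functions
\begin{equation}
\label{modes}
\nu=\rho\,(A\cdot N_0+iw_0),\qquad A\in\R^3,\ w_0\in\R .
\end{equation}
The translation mode $\rho'$ corresponds to $A=-i$, $w_0=0$.

For real $\nu$, the next inequality is an infinitesimal form of B\"ar's eigenvalue estimate
\cite{Bar}.

\begin{lemma}
\label{hessian}
We have $2B(\nu)\le\|\nu\|^2-\frac13\|\nu-\Pi\nu\|^2$.
\end{lemma}

{\sc Proof.} All norms and products below are taken on $S^2$. By self-adjointness,
$$
B=(v,\T^{-1}v)-(wN_0,\T^{-1}wN_0).
$$
We have $\T^{-1}=(\T+1)(-\Delta_{S^2})^{-1}$, and $\T$ maps real functions to
imaginary ones. So the first term is at most $\frac12\|v_1\|^2+\frac16\|v-v_1\|^2$, where
$v_1$ is the component of $v$ of degree one.

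The component of $wN_0$ in $N_0\H$ is $w_0N_0$,
where $w_0$ is the mean of $w$. The other negative eigenvalues of $\T$ are at most
$-3$. So the second term, with its minus sign, is at most
$\frac12\|w_0\|^2+\frac13\|w-w_0\|^2$. This proves the lemma.

\medskip

The next lemma uses the fact that $f$ takes values in $\R^3$.

\begin{lemma}
\label{real}
There is an absolute constant $c_0>0$ with the following property. Take the
sequence of Proposition \ref{two} near a level $y_a$ with $\sigma_a=1$. Let
$\hat\psi\in\psi\H+\psi f\H$, and let $\psi^s$ be symmetric spinors tending to $\psi_0$
locally uniformly. Suppose that, for some positive numbers $\eps\to0$,
$$
\eps^{-1}(\hat\psi-\psi^s)\rightharpoonup\psi_0\lambda_\nu\quad\mbox{in }L^4_{loc},
\qquad\mbox{where}\quad(\nu,\rho')=0 .
$$
Then $2B(\nu)\le(1-c_0)\|\nu\|^2$.
\end{lemma}

{\sc Proof.} For a spinor $\phi$ consider the period
$$
P[\phi](y)=\int_0^{2\pi}\phi^{-1}j\,\bar\phi^{-1}dx .
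$$
For $\psi^s=\varphi e^{ix/2}$ the integrand is $|\varphi|^{-2}je^{ix}$, so $P[\psi^s]=0$.

Since $\hat\psi\to\psi_0$, $\psi\to\psi_0$ and $f\to f_0$, we can write
$\hat\psi=\psi(1-ft)s$ with quaternions $t\to0$ and $s\to1$. In particular
$\hat\psi^{-1}\to\psi_0^{-1}$ in every $L^p_{loc}$. Using
$\phi^{-1}-\phi_1^{-1}=\phi^{-1}(\phi_1-\phi)\phi_1^{-1}$, we obtain, in the sense of
distributions,
\begin{equation}
\label{dP}
\eps^{-1}P[\hat\psi]\to\dot P_\nu
=-\int_0^{2\pi}(\lambda_\nu f_{0x}+f_{0x}\bar\lambda_\nu)\,dx .
\end{equation}

On the other hand, put $G=(1-ft)^{-1}f$. Then $G_x=(1-ft)^{-1}f_x(1-tf)^{-1}$. Since
$\bar f=-f$ and $\psi^{-1}j\bar\psi^{-1}=f_x$, we have
$$
s\,\hat\psi^{-1}j\,\bar{\hat\psi}{}^{-1}\bar s=(1-ft)^{-1}f_x(1+\bar tf)^{-1}
=G_x-2(\Re t)\,G_xf(1+\bar tf)^{-1}.
$$
The integral of $G_x$ over a circle vanishes, and
$\int_0^{2\pi}f_{0x}f_0\,dx=2\pi i\cosh^2y$. Therefore
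$$
P[\hat\psi]=-2(\Re t)\bigl(2\pi i\cosh^2y+o(1)\bigr)\quad\mbox{in }L^1_{loc}.
$$
Comparing with (\ref{dP}), we see that $\Re t=O(\eps)$ and that $\dot P_\nu$ is a
multiple of $i\cosh^2y$. Fix a test function $\zeta(y)$ with $\int\zeta=1$ and
$\int\zeta\cosh^2y=0$. Then the bounded linear functional
$\Lambda(\nu)=\int\zeta\dot P_\nu\,dy$ vanishes at our $\nu$.

For the modes (\ref{modes}) we have
$2\lambda_\nu=A\cdot N_0+N_0\times A-w_0N_0$, and hence
$$
-(\lambda_\nu f_{0x}+f_{0x}\bar\lambda_\nu)=A\times f_{0y}+w_0f_{0y},\qquad
\Lambda=2\pi(A\times i+w_0i).
$$
The hypothesis $(\nu,\rho')=0$ says that $A\perp i$ for $\Pi\nu$, and on such modes
$\Lambda$ is injective. Thus
$$
\|\Pi\nu\|\le C|\Lambda(\Pi\nu)|=C|\Lambda(\nu-\Pi\nu)|\le C'\|\nu-\Pi\nu\| .
$$
Lemma \ref{hessian} now gives the assertion. This proves the lemma.

\medskip

{\sc Two solitons.}
We return to the sequence of Proposition \ref{two}. The map
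$\phi\mapsto i\phi\,i^{-1}$ changes the sign of the potential and takes $\psi_0$ to
$\bar\varphi_0e^{ix/2}$. Together with $f\to-f$, it reduces any statement near a level with
$\sigma_a=-1$ to the case $\sigma_a=1$. We state local results for $\sigma_a=1$.

Let $\varsigma=\pm1$ be the sign by which the period $\alpha+iT$ multiplies
spinors. Put
$$
\omega_a(z)=\sum_{l\in\Z}\varsigma^l\psi_0\bigl(z-iy_a+l(\alpha+iT)\bigr),\qquad
\eta_a=D\omega_a ,
$$
with $\psi_0$ replaced by $\bar\varphi_0e^{ix/2}$ if $\sigma_a=-1$. Since
$|\psi_0|^2=\rho\le2e^{-|y|}$ and $\ell\le T/2$, we have
\begin{equation}
\label{tails}
\begin{array}{c}
\|\rho_a\omega_a-\eta_a\|_{4/3}=O(e^{-\ell}),\qquad
\bigl\||\omega_a|^2-|\rho_a|\bigr\|=O(Te^{-\ell}),\qquad
(\rho_1,\rho_2)=O(Te^{-\ell}),\\[2mm]
|\omega_a|^2\le C|\rho_a|,\qquad
\|\rho_b\omega_a\|_{4/3}=O(e^{-\ell/2})\quad(b\ne a).
\end{array}
\end{equation}
The following lemma is a Lyapunov--Schmidt reduction which is uniform in $T$.

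\begin{lemma}
\label{reduce}
Let $p$ be a sequence of complex potentials with $\|p-q_*\|\to0$.

1) For large indices, and for all $g\in L^{4/3}$ and $d\in\H^2$, the problem
\begin{equation}
\label{grushin}
(D-p)\xi=g+\eta_1\gamma_1+\eta_2\gamma_2,\qquad
\langle\eta_b,\xi\rangle=d_b\quad(b=1,2)
\end{equation}
has a unique solution $(\xi,\gamma)\in W^{1,4/3}\times\H^2$. It satisfies
$\|\xi\|_4+|\gamma|\le C(\|g\|_{4/3}+|d|)$, with $C$ independent of the index.

2) Let $\nu$ be complex functions with $\|\nu\|=1$ and with weak limits $\nu_b$ near $y_b$.
Let $d=0$ and $g=\nu\omega_a+o(1)$ in $L^{4/3}$. Then
$\xi\rightharpoonup\psi_0\lambda_{\nu_a}$ near $y_a$, and
$(\omega_b,\nu\xi)\to\delta_{ab}B(\nu_a)$.
\end{lemma}

{\sc Proof.} On antiperiodic functions on $\Cy$, the kernel of $D^{-1}$ is
$O(1/|z|)$ near the origin and $O(e^{-|y|/2})$ at infinity. Hence
$D^{-1}:L^{4/3}(\Sigma)\to L^4(\Sigma)$ is bounded uniformly in $T$. The problem
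(\ref{grushin}) is Fredholm of index zero, so for 1) it suffices to prove the estimate.

Suppose that $\|\xi\|_4+|\gamma|=1$, while $g\to0$ and $d\to0$. By elliptic estimates,
$\xi$ converges near $y_a$ weakly in $L^4$ and strongly in $L^2_{loc}$. Write the limit as
$\psi_0\lambda$, so that $\lambda\in L^4(S^2)$. By (\ref{sphere}), $\lambda$ has mean zero and
$\T\lambda=\lim\gamma_a$. The two punctures are removable for $L^4$ solutions.
Hence $\lim\gamma_a=0$ and $\lambda=0$. It follows that $p\xi\to0$ in $L^{4/3}$.
So $D\xi\to0$ in $L^{4/3}$ and $\xi\to0$ in $L^4$, a contradiction.

In case 2) the same passage to the limit near $y_a$ gives $\T\lambda=V+\mathrm{const}$, where $V$
corresponds to $\nu_a$. So $\lambda=\lambda_{\nu_a}$. Near the other level it gives $\lambda=0$.
The last assertion follows from the strong convergence of $\xi$ in $L^2_{loc}$ and
the decay of $\omega_b$. This proves the lemma.

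\medskip

Take $p=\kappa$. By 1), the map $\phi\mapsto(\langle\eta_1,\phi\rangle,\langle\eta_2,\phi\rangle)$
is injective on the kernel of $D-\kappa$. So this kernel is exactly
$\psi\H+\psi f\H$, and the map is a bijection from it onto $\H^2$.

\section{The Willmore problem in long conformal classes}
\label{sec5}

{\sc Non-rectangular classes.}

\begin{proposition}
\label{phase}
Suppose that the sequence of Proposition \ref{two} satisfies
$\W(f)\le8\pi+e^{-T}$. Then $\alpha=O(e^{-3T/20})$. If in addition $\alpha=0$ and
$\sigma_1=\sigma_2$, then $\varsigma=-1$.
\end{proposition}

{\sc Proof.} Move $y_1,y_2$ by $o(1)$ so as to minimize $\|\kappa-q_*\|$. Put
$n=\kappa-q_*$ and $\eps=\|n\|$. Then $(n,\rho_a')=0$. Put
$e_a=q_*\omega_a-\eta_a$. By (\ref{tails}), $\|e_a\|_{4/3}=O(e^{-\ell/2})$.

Let $\omega_a+\xi_a$ be the element of the kernel of $D-\kappa$ with
$\langle\eta_b,\xi_a\rangle=0$ for $b=1,2$. Then
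$(D-\kappa)\xi_a=n\omega_a+e_a$, so $\|\xi_a\|_4\le C(\eps+e^{-\ell/2})$ by Lemma \ref{reduce}. Pairing the
equation $(D-\kappa)(\omega_a+\xi_a)=0$ with $\omega_b$ gives
\begin{equation}
\label{pair}
\langle e_b,\omega_a+\xi_a\rangle+\langle\omega_b,n(\omega_a+\xi_a)\rangle=0 .
\end{equation}

We first show that $\eps\le e^{-2\ell/5}$. Suppose not. Put $\nu=n/\eps$, and let $\nu_a$ be its weak
limits near $y_a$. Then $\|\nu_1\|^2+\|\nu_2\|^2\le1$. Lemma \ref{reduce}, 2) applies
to $\xi_a/\eps$. Lemma \ref{real}, with $\hat\psi=\omega_a+\xi_a$ and $\psi^s=\psi_0$,
then gives
$$
2B(\nu_1)+2B(\nu_2)\le1-c_0 .
$$
Take the real part of (\ref{pair}) with $b=a$. By (\ref{tails}) and $\ell\ge cT$, the
terms containing $e_a$ are $o(\eps^2)$, and we obtain
$$
(\rho_a,n)=-\eps^2B(\nu_a)+o(\eps^2).
$$
Also $\|q_*\|^2\ge8\pi-o(\eps^2)$. Therefore
$$
\W(f)=\|q_*\|^2+2(q_*,n)+\eps^2\ge8\pi+(c_0-o(1))\eps^2 .
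$$
This contradicts the hypothesis, since $\eps^2>e^{-2T/5}$.

Now take $a=1$ and $b=2$ in (\ref{pair}). By (\ref{tails}) and the bound on $\eps$,
\begin{equation}
\label{overlap}
\langle\omega_2,\eta_1\rangle=O(e^{-4\ell/5}).
\end{equation}
Let $\ell_1=y_2-y_1\in(0,T)$ and $\ell_2=T-\ell_1$, so that $\ell=\min(\ell_1,\ell_2)$.
Unfolding the integral to $\Cy$ gives
$$
\langle\omega_2,\eta_1\rangle=\sigma_1\sum_{l\in\Z}\varsigma^le^{-il\alpha/2}I(\ell_1-lT),
\qquad
I(d)=2\pi\int_{\R}\frac{\cosh(y-d/2)\,dy}{\cosh^2y\,\cosh(y-d)} ,
$$
if $\sigma_1=\sigma_2$. If $\sigma_1\ne\sigma_2$, the numerator is $\sinh(y-d/2)$.
In both cases $I(d)=\pm4\pi e^{-|d|/2}+O(e^{-|d|})$, and in the first case the sign is
$+$. So (\ref{overlap}) becomes
$$
e^{-\ell_1/2}\pm\varsigma\,e^{-i\alpha/2}e^{-\ell_2/2}=O(e^{-4\ell/5}).
$$
Hence $\ell_1-\ell_2\to0$, $\ell=T/2+o(1)$, and
$1\pm\varsigma e^{-i\alpha/2}=O(e^{-3T/20})$. Since $|\alpha|\le\pi$, both assertions follow. This
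proves the proposition.

\begin{theorem}
\label{twist}
There is $T_0$ such that $\M(\alpha,T)>8\pi$ whenever $T\ge T_0$ and
$e^{-T/7}\le|\alpha|\le\pi$.
\end{theorem}

{\sc Proof.} Otherwise there is a sequence of immersions with $T\to\infty$,
$|\alpha|\ge e^{-T/7}$ and $\W\le8\pi+e^{-T}$. This contradicts Proposition
\ref{phase}, because $3/20>1/7$. This proves the theorem.

\medskip

{\sc Rectangular classes.}

\begin{theorem}
\label{symmetry}
There are $T_0$ and $c>0$ such that, for $T\ge T_0$, every conformal immersion
$f:\Sigma_{0,T}\to\R^3$ with $\W(f)<8\pi$ satisfies
$$
\W(f)\ge\M(0,T)+c\,\|\kappa-q\|^2,\qquad
q(y)=\frac1{2\pi}\int_0^{2\pi}\Re\kappa\,dx .
$$
\end{theorem}

{\sc Proof.} Suppose that the inequality with $c=c_0/2$ fails along a sequence with
$T\to\infty$. Put $n=\kappa-q$ and $\eps=\|n\|$. Then $\eps>0$ and
$\W(f)=\|q\|^2+\eps^2$.

By the Li--Yau inequality \cite{LY}, the immersions are embeddings. By
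Propositions \ref{two} and \ref{phase}, after replacing $f$ by $-f$ if necessary, we have
$\sigma_1=\sigma_2=1$ and $\varsigma=-1$. Since $q$ is the orthogonal projection of
$\kappa$ onto the real functions of $y$, we also have $\eps\to0$ and $\|q-q_*\|\to0$.

{\sl Step 1: the reduced matrix.} For a potential $p$ with $\|p-q_*\|\to0$, Lemma
\ref{reduce} defines spinors $\psi^1(p),\psi^2(p)$ and a quaternionic $2\times2$ matrix
$S(p)$ by
$$
(D-p)\psi^a(p)=\sum_b\eta_bS_{ba}(p),\qquad
\langle\eta_b,\psi^a(p)\rangle=4\pi\delta_{ab}.
$$
The same lemma shows that $\|\psi^a(p)-\omega_a\|_4\to0$. The kernel of $D-p$ is
isomorphic to the kernel of $S(p)$. In particular $S(\kappa)=0$.

If $p$ is a real function of $y$, then the $\psi^a(p)$ are symmetric and $S(p)$ is
real. Indeed, on symmetric spinors the problem restricts to a system of ordinary
differential equations which has index zero and trivial kernel. Since $D-p$ is then self-adjoint,
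$S(p)$ is a symmetric matrix, and for every other potential $\tilde p$
\begin{equation}
\label{variation}
4\pi\bigl(S_{ba}(\tilde p)-S_{ba}(p)\bigr)
=-\langle\psi^b(p),(\tilde p-p)\psi^a(\tilde p)\rangle .
\end{equation}

{\sl Step 2: the effect of averaging.} Put $\nu=n/\eps$, with weak limits $\nu_a$ near $y_a$, and put
$$
\xi_a=\eps^{-1}\bigl(\psi^a(\kappa)-\psi^a(q)\bigr).
$$
This spinor solves (\ref{grushin}) with $p=q$, $d=0$ and $g=\nu\psi^a(\kappa)$. So Lemma
\ref{reduce}, 2) applies.

The $\nu_a$ are orthogonal to the real functions of $y$, and in particular to $\rho'$.
The symmetric spinor $\psi^a(q)$ tends to $\psi_0$ locally uniformly near $y_a$, since it solves an ordinary
differential equation with coefficients bounded in $L^2$. Lemma \ref{real} therefore gives
\begin{equation}
\label{gap}
2B(\nu_1)+2B(\nu_2)\le1-c_0 .
\end{equation}

For symmetric spinors $\phi_1,\phi_2$, the function $\Re(\bar\phi_1n\phi_2)$ is
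$\Re n$ times a function of $y$. So $(\psi^b(q),n\psi^a(q))=0$. The real part of
(\ref{variation}) with $p=q$ and $\tilde p=\kappa$ now gives
$$
4\pi S_{ba}(q)=\eps^2(\psi^b(q),\nu\xi_a)=\eps^2\delta_{ab}B(\nu_a)+o(\eps^2).
$$

{\sl Step 3: the correction.} Put
$$
r=q+\frac{\eps^2}{4\pi}\bigl(B(\nu_1)\rho_1+B(\nu_2)\rho_2\bigr).
$$
We have $\langle\psi^b,\rho_c\psi^a\rangle\to4\pi$ if $a=b=c$, and the limit is zero
otherwise. So (\ref{variation}) gives $S(r)=o(\eps^2)$. Since $(q,\rho_a)\to4\pi$,
(\ref{gap}) gives
\begin{equation}
\label{energy}
\|r\|^2\le\W(f)-c_0\eps^2+o(\eps^2).
\end{equation}
By (\ref{variation}) again, the derivative of $S(r+Eq_*)$ in $E$ is $-1+o(1)$ for
$|E|\le\eps^2$. So the two eigenvalues of this symmetric matrix vanish at points
$E_1\le E_2$, both $o(\eps^2)$. For the potentials $r+E_1q_*$ and $r+E_2q_*$, the system
(\ref{zs}) has an antiperiodic solution. If $E_1=E_2$, all its solutions are
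antiperiodic.

{\sl Step 4: closing up.} Let $\Phi_1,\Phi_2$ be the period maps of
(\ref{pruefer}) for these two potentials. There are $\beta_a$ and odd integers $m_a$ with
$\Phi_a(\beta_a)=\beta_a+m_a\pi$.

Each potential has the form $q_*+e$ with $q_*>0$ and $\|e\|\to0$. Where
$\sin2\beta\ge\frac12$ we have $\beta'\ge\frac14-|e|\ge-e^2$. So $\beta$ cannot decrease
by $\pi$ over a period. Hence $m_a\ge1$.

We claim that $\Phi_2(\beta)\ge\beta+\pi$ for all $\beta$. This is clear if $E_1=E_2$, and
also if $m_2\ge3$. Let $E_1<E_2$ and $m_2=1$. The monodromy for $E_2$ has the double eigenvalue
$-1$, so $\Phi_2(\beta)-\beta-\pi$ does not change sign. This function is positive at
$\beta_1$, because $q_*>0$ implies $\Phi_2>\Phi_1$. The claim follows.

Lemma \ref{halving} and (\ref{energy}) now give
$$
\M(0,T)\le\|r+E_2q_*\|^2\le\W(f)-c_0\eps^2+o(\eps^2).
$$
This contradicts the choice of the sequence and proves the theorem.

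\medskip

To identify the minimizers we use three published results.

(a) For every $T>2\sqrt3\,\pi$ there is a two-lobed Delaunay torus conformally
equivalent to $\Sigma_{0,T}$, and its energy is less than $8\pi$ \cite{KSS,HHN}.

(b) If the infimum of $\W$ in a conformal class of tori in $\R^3$ is less than
$8\pi$, then it is attained by a smooth embedding. The minimizers are constrained Willmore
surfaces \cite{KS}.

(c) An isothermic constrained Willmore torus in the three-space with $\W<8\pi$ is
M\"obius equivalent to a homogeneous torus or to a two-lobed Delaunay torus \cite{HHN}.

\begin{theorem}
\label{delaunay}
There is $T_0$ such that, for every $T\ge T_0$, the Willmore functional attains its
minimum on the conformal immersions of $\Sigma_{0,T}$ into $\R^3$, and every
minimizer is M\"obius equivalent to a two-lobed Delaunay torus.
\end{theorem}

{\sc Proof.} By (a), $\M(0,T)<8\pi$. By (b), a minimizer $f$ exists. By Theorem
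\ref{symmetry}, its potential $\kappa$ is a real function of $y$. So the coordinate lines are
curvature lines, and $f$ is isothermic. The homogeneous torus in this conformal class has
energy $\pi^2(T/2\pi+2\pi/T)$, which exceeds $8\pi$ for large $T$. Hence (c) gives the
assertion. This proves the theorem.

\section{The spectral curve and the four-space}
\label{sec6}

The potential of a Delaunay torus is an elliptic function of $y$. It is a one-gap potential of the
system (\ref{zs}). So the minimizers of Theorem \ref{delaunay} have an elliptic spectral
curve, while a general torus has a spectral curve of infinite genus. A deformation
in $\R^3$ that preserves $\W$ and the conformal class takes minimizers to minimizers.
In long rectangular classes it therefore cannot lead out of the Delaunay family and its M\"obius images. This
agrees with the expectation in \cite{T1} that minimizers are stationary under
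soliton deformations.

Theorem \ref{twist} has no analogue in $\R^4$. Lamm and Sch\"atzle \cite{LS} showed
that every conformal class of tori has an immersion into $\R^4$ with $\W=8\pi$. So in
the classes of Theorem \ref{twist} the infimum depends on the codimension.
Every torus is also a branched double cover of a round sphere, with energy $8\pi$.
In these classes that value is not a limit of energies of smooth conformal immersions
into $\R^3$.

Our proof uses the three-dimensional target in Proposition \ref{two} and in Lemma
\ref{real}. We do not know whether the Delaunay tori also minimize among tori in $\R^4$.

\begin{thebibliography}{99}

\bibitem{Bar}
C. B\"ar, Lower eigenvalue estimates for Dirac operators,
Math. Ann. {\bf 293} (1992).

\bibitem{BLPP}
C. Bohle, K. Leschke, F. Pedit, U. Pinkall, Conformal maps from a 2-torus to the
4-sphere, arXiv:0712.2311.

\bibitem{BM}
H. Brezis, F. Merle, Uniform estimates and blow-up behavior for solutions of
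$-\Delta u=V(x)e^u$ in two dimensions, Comm. Partial Differential Equations {\bf 16} (1991).

\bibitem{HHN}
L. Heller, S. Heller, C.B. Ndiaye, Isothermic constrained Willmore tori in
3-space, Ann. Global Anal. Geom. {\bf 60} (2021).

\bibitem{HHN2}
L. Heller, S. Heller, C.B. Ndiaye, Stability properties of 2-lobed Delaunay tori in
the 3-sphere, Differential Geom. Appl. {\bf 79} (2021).

\bibitem{HN}
L. Heller, C.B. Ndiaye, First explicit constrained Willmore minimizers of
non-rectangular conformal class, Adv. Math. {\bf 386} (2021).

\bibitem{HP}
L. Heller, F. Pedit, Towards a constrained Willmore conjecture, in: Willmore
Energy and Willmore Conjecture, CRC Press, 2018.

\bibitem{KSS}
M. Kilian, M.U. Schmidt, N. Schmitt, Flows of constant mean curvature tori in the
3-sphere: the equivariant case, J. Reine Angew. Math. {\bf 707} (2015).

\bibitem{KL}
E. Kuwert, Y. Li, $W^{2,2}$-conformal immersions of a closed Riemann surface into
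$\R^n$, Comm. Anal. Geom. {\bf 20} (2012).

\bibitem{KS}
E. Kuwert, R. Sch\"atzle, Minimizers of the Willmore functional under fixed
conformal class, J. Differential Geom. {\bf 93} (2013).

\bibitem{LS}
T. Lamm, R. Sch\"atzle, Conformal Willmore tori in $\R^4$,
J. Reine Angew. Math. {\bf 742} (2018).

\bibitem{LaS}
J. Langer, D. Singer, Curves in the hyperbolic plane and mean curvature of tori in
3-space, Bull. London Math. Soc. {\bf 16} (1984).

\bibitem{LY}
P. Li, S.-T. Yau, A new conformal invariant and its applications to the Willmore
conjecture and the first eigenvalue of compact surfaces, Invent. Math. {\bf 69} (1982).

\bibitem{MN}
F.C. Marques, A. Neves, Min-max theory and the Willmore conjecture,
Ann. of Math. {\bf 179} (2014).

\bibitem{NS}
C.B. Ndiaye, R. Sch\"atzle, Explicit conformally constrained Willmore minimizers in
arbitrary codimension, Calc. Var. Partial Differential Equations {\bf 51} (2014).

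\bibitem{PP}
F. Pedit, U. Pinkall, Quaternionic analysis on Riemann surfaces and differential
geometry, Doc. Math., Extra Vol. ICM II (1998).

\bibitem{R}
T. Rivi\`ere, Lipschitz conformal immersions from degenerating Riemann surfaces with
$L^2$-bounded second fundamental forms, Adv. Calc. Var. {\bf 6} (2013).

\bibitem{SW}
C. Scharrer, A. West, Bubble classification of immersions at the boundary of the
moduli space with $8\pi$ Willmore energy, preprint, 2025.

\bibitem{Sch}
M.U. Schmidt, A proof of the Willmore conjecture, arXiv:math/0203224.

\bibitem{Sim}
L. Simon, Existence of surfaces minimizing the Willmore functional,
Comm. Anal. Geom. {\bf 1} (1993).

\bibitem{T1}
I.A. Taimanov, Modified Novikov--Veselov equation and differential geometry of
surfaces, Amer. Math. Soc. Transl. Ser. 2, {\bf 179} (1997).

\bibitem{T}
I.A. Taimanov, Surfaces in the four-space and the Davey--Stewartson equations,
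J. Geom. Phys. {\bf 56} (2006).

\bibitem{Wn}
The Willmore conjecture for 2-tori in the $n$-sphere, preprint, arXiv:2612.14351.

\end{thebibliography}

\end{document}
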